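\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\tA}{\tilde{\mathcal{A}}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sd}{sd}

\begin{document}
\title{A rate of convergence for the KPZ line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the scaled KPZ line ensemble converges to the parabolic Airy line ensemble in total variation, at a polynomial rate. For the top $k$ curves on $[-L,L]$, the distance at time $t$ is at most $Ck^3Lt^{-1/12}(\log t)^7$; for large $t$ it is at least $ct^{-1/3}$. We also construct a coupling of the two ensembles with an explicit error bound at every depth. The proofs are based on a maximum principle for partial sums of the curves, which compares Gibbsian line ensembles with different interactions.
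\end{abstract}

\maketitle

\section{Introduction}
\subsection{Kardar-Parisi-Zhang equation}
The KPZ equation \cite{KPZ}
\[
\partial_t\mathcal H=\tfrac12\partial_x^2\mathcal H+\tfrac12(\partial_x\mathcal H)^2+\dot W
\]
describes an interface driven by a space-time white noise $\dot W$. Its narrow wedge solution is $\log\mathcal Z_1(t,x)$, where $\mathcal Z_1$ solves $\partial_t\mathcal Z_1=\frac12\partial_x^2\mathcal Z_1+\mathcal Z_1\dot W$ with initial data $\delta_0$. At large times this solution fluctuates on the scale $t^{1/3}$ and is correlated over distances of order $t^{2/3}$. The Tracy--Widom limit of its one-point law was obtained in \cite{ACQ,SS} from an exact formula. Convergence of the spatial process to the Airy$_2$ process is due to Quastel and Sarkar \cite{QS} and Vir\'ag \cite{Vir}. The subject of this paper is the speed of that convergence and of its multi-layer version.

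\subsection{The KPZ line ensemble and the Airy line ensemble}
O'Connell and Warren \cite{OW} constructed the partition function $\mathcal Z_n(t,x)$ of $n$ non-intersecting continuum polymers from $(0,0)$ to $(t,x)$. It is $p(t,x)^n$ times a chaos series in $\dot W$, where $p$ is the heat kernel. The kernels of the series are the correlation functions of $n$ non-intersecting Brownian bridges. Put $\mathcal Z_0=1$.

\begin{definition}
The KPZ line ensemble and the scaled KPZ line ensemble are given, for $n\in\N$ and $x\in\R$, by
\begin{align}
\mathcal H^t_n(x)&=\log\frac{\mathcal Z_n(t,x)}{\mathcal Z_{n-1}(t,x)}+\log\big(t^{1-n}(n-1)!\big),\label{eq:KPZLE}\\
\fH^t_n(x)&=t^{-1/3}\Big(\mathcal H^t_n(t^{2/3}x)+\frac t{24}\Big)+(n-1)t^{-1/3}\log t^{2/3}.\label{eq:scaled}
\end{align}
\end{definition}

The ensemble $\mathcal H^t$ was constructed by Corwin and Hammond \cite{CH16}, and the formula \eqref{eq:KPZLE} was proved by Nica \cite{Nic}. The scaling \eqref{eq:scaled} is that of Wu \cite{Wu21a}. The additive constant in \eqref{eq:KPZLE} is not displayed in \cite{Wu21a}, but it is needed for the Gibbs property used there; see \cite{Nic,DS}.

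\begin{definition}
Let $\mathcal A=(\mathcal A_1>\mathcal A_2>\cdots)$ be the Airy line ensemble \cite{PS,CH14}, the continuous ordered line ensemble that is determinantal with the extended Airy kernel. The parabolic Airy line ensemble is $\tA_n(x)=2^{-1/3}\mathcal A_n(2^{-1/3}x)-x^2/2$.
\end{definition}

\subsection{$\mathbf H$-Brownian Gibbs property}
Both ensembles can be resampled with Brownian bridges. For $\tA$ the bridges are conditioned not to meet \cite{CH14}. For $\fH^t$ they may cross, and each adjacent pair carries the weight $\exp(-\int\mathbf H_t(\fH^t_{n+1}-\fH^t_n))$ with $\mathbf H_t(r)=e^{t^{1/3}r}$ \cite{CH16}. From this property Wu derived local fluctuation estimates, tightness of $\fH^t$, and the Gibbs property of its limit points. Combined with \cite{QS,Vir,DM}, these gave the following result.

\begin{theorem}[{\cite[Theorem 1.8]{Wu21a}}]\label{thm:Wu}
As $t\to\infty$, $\fH^t$ converges in law to $\tA$ for the topology of uniform convergence on compact subsets of $\N\times\R$.
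\end{theorem}

A second proof follows from the characterization of the Airy line ensemble by Aggarwal and Huang \cite{AH}. The regularity estimates of \cite{Wu21a} have since been sharpened. Wu compared the curves with Brownian bridges in \cite{Wu21b}, and used log-concavity in \cite{Wu24} to obtain Gaussian fluctuation bounds that are uniform in the index. Dauvergne and Syed \cite{DS} computed the exponential moments of the gaps, and located $\mathcal H_n^t$ up to an error $n^{3/4+\epsilon}$ for fixed $t$. Neither proof of Theorem~\ref{thm:Wu} provides a rate. To our knowledge no rate was known at the level of processes, even for the top curve.

\subsection{Main results}
Our main result replaces weak convergence by convergence in total variation. It gives a polynomial rate, and it allows the window to grow polynomially in $t$.

\begin{theorem}[Rate of convergence]\label{thm:TV}
There is a universal constant $C$ such that for all $t\ge2$, $k\in\N$ and $L\ge1$,
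\[
\TV\Big(\fH^t\big|_{[1,k]_\Z\times[-L,L]},\ \tA\big|_{[1,k]_\Z\times[-L,L]}\Big)\le Ck^3L\,t^{-1/12}(\log t)^7 .
\]
\end{theorem}

The case $k=1$ is a rate for the convergence of the narrow wedge KPZ equation to the Airy$_2$ process. Theorem~\ref{thm:TV} is deduced from a pathwise approximation.

\begin{theorem}[Coupling]\label{thm:coupling}
There is a universal constant $C$ with the following property. For each $t\ge2$, $\fH^t$ and $\tA$ can be coupled so that, with probability at least $1-t^{-10}$,
\[
\Big|\frac1k\sum_{i=1}^k\big(\fH^t_i(x)-\tA_i(x)\big)\Big|\le C\big(t^{-1/12}+kt^{-1/3}\big)\log^6(kt)\qquad\text{for all }k\in\N,\ |x|\le t.
\]
\end{theorem}

The average of the top $k$ Airy curves at $x=0$ has order $-k^{2/3}$, so the error is of lower order whenever $k\le t^{1-\epsilon}$. On the polynomial scale this is the whole range: by \cite[Remark 1.3]{DS}, a KPZ curve of index at least $t^{1+\epsilon}$ typically lies above the first curve. Along the way we prove a rigidity estimate that holds at every depth and for all $t\geq1$.

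\begin{theorem}[Rigidity]\label{thm:rigid}
There is a universal constant $C$ such that for all $t\ge1$ and $k\in\N$, the standard deviation of $k^{-1}\sum_{i\le k}\fH_i^t(0)$ is at most $C(k^{-1/3}+t^{-1/12}k^{-1/4})\log^4(2kt)$.
\end{theorem}

The one-point law has a correction of order $t^{-1/3}$, as was observed in \cite{SS}. This limits the possible rate.

\begin{proposition}\label{pro:lower}
We have $\liminf_{t\to\infty}t^{1/3}\,\TV(\fH_1^t(0),\tA_1(0))>0$. Moreover, $t^{1/3}(\E\fH^t_1(0)-\E\tA_1(0))\to-\gamma$, where $\gamma$ is Euler's constant.
\end{proposition}

\begin{remark}
For a fixed window, the optimal exponent in Theorems~\ref{thm:TV} and~\ref{thm:coupling} therefore lies in $[1/12,1/3]$. We expect it to be $1/3$, but we have not been able to prove this.
\end{remark}

\subsection{Framework to compare Gibbsian line ensembles}
This subsection is informal. The standard monotone couplings compare heights \cite{CH14,CH16} or gaps \cite{AH} of two ensembles with the same interaction. A stronger repulsion raises one curve and lowers its neighbor, so heights are not monotone in the interaction. We work instead with the partial sums $S_k=\sum_{i\le k}(\fH^t_i+x^2/2)$, in which the internal forces cancel. Under the Langevin dynamics, run in an auxiliary time $s$, they satisfy
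\[
\partial_sS_k=\partial_x^2S_k-k+\beta_t(2S_k-S_{k-1}-S_{k+1})+\text{noise},\qquad\beta_t(r)=t^{1/3}e^{-t^{1/3}r}.
\]
As $\beta_t$ is decreasing, this equation is parabolic in $(k,x)$. Its comparison principle applies to solutions with different nonlinearities.

We drive the ensembles with parameters $t$ and $\tau\ge t$ by the same noise, and compare $S_k/k$ in a region $k\le n$. There are three sources of error.
\begin{itemize}
\item Both interactions are hard walls up to a displacement of about $t^{-1/3}$. This costs $nt^{-1/3}$.
\item The sides of the region and the initial data must be forgotten. Using an ensemble of smaller curvature as a barrier, we show that this happens over a distance of about $n^{1/3}$.
\item Over that distance the boundary value $S_n/n$ varies no more than an average of $n$ independent Brownian motions, that is, by about $n^{-1/3}$.
\end{itemize}
The choice $n=t^{1/4}$ gives the error $t^{-1/12}$, up to a common vertical shift. The same comparison with $\tau=t$ shows that the shift is almost deterministic, and the one-point formula identifies it.

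Several ingredients have precedents. Coupling interface models through a common Langevin noise is due to Funaki and Spohn \cite{FS}. Comparing different nonlinear diffusions after integrating in space is a familiar device for filtration equations \cite{Vaz}. Comparisons with ensembles of a different curvature appear in \cite{AH,DS}. Our bound on time increments uses the forward-backward decomposition of Lyons and Zheng \cite{LZ}.

\subsection{Outline}
Section~\ref{sec:inputs} collects the known results that we use. Section~\ref{sec:proofs} derives the main results from one comparison estimate, Proposition~\ref{pro:key}, which is proved in Section~\ref{sec:key}. Appendix~\ref{sec:tail} contains two tail bounds for the dynamics.

\subsection{Notations}
We write $[a,b]_\Z=[a,b]\cap\Z$, $\sd$ for the standard deviation and $\osc_Qf=\sup_Qf-\inf_Qf$. The letters $C,c$ stand for positive universal constants whose values may vary. A random variable $\xi$ is \emph{$v$-sub-Gaussian} if $\E e^{\lambda\xi}\le e^{\lambda^2v/2}$ for all $\lambda\in\R$. For a line ensemble $X$ we put
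\[
g^X_k=X_k-X_{k+1},\qquad\bar X_k=\frac1k\sum_{i=1}^kX_i .
\]
If $S_k=k\bar X_k$ and $S_0=0$, then $g_k^X=2S_k-S_{k-1}-S_{k+1}$.

\section{KPZ line ensemble and $\mathbf H$-Brownian Gibbs property}\label{sec:inputs}
\subsection{The stationary ensembles}
All Brownian bridges have diffusion parameter one.

\begin{definition}\label{def:Gibbs}
Let $a>0$ and let $V:\R\to[0,\infty)$ be smooth, convex and decreasing. A line ensemble $X$ is Gibbsian with gravity $a$ and potential $V$ if the following holds for every $n\in\N$ and every interval $[x,y]$. Conditionally on $X$ outside $[1,n]_\Z\times(x,y)$, the law of $(X_1,\dots,X_n)$ on $[x,y]$ has density proportional to
\begin{equation}\label{eq:weight}
W(z)=\exp\Big(-\sum_{k=1}^n\int_x^y\big(az_k+V(z_k-z_{k+1})\big)\Big),\qquad z_{k}:=X_{k}\text{ for }k=n+1,
\end{equation}
with respect to $n$ independent Brownian bridges with the given endpoints.
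\end{definition}

Set $V_t(r)=e^{-t^{1/3}r}$, $\beta_t=-V_t'$, and
\[
X^t_k(x)=\fH^t_k(x)+x^2/2,\qquad Z^t_k(x)=2^{1/3}X^t_k(2^{-2/3}x).
\]

\begin{proposition}\label{pro:inputs}
The following hold for every $t\geq1$.
\begin{enumerate}[label=(\alph*)]
\item $X^t$ is Gibbsian with gravity $1$ and potential $V_t$, and $Z^t$ is Gibbsian with gravity $1/2$ and potential $2^{-2/3}V_t(2^{-1/3}\,\cdot)$.
\item $X^t$ is stationary and ergodic under shifts of $x$.
\item For $b\in\R^k$, the variable $\sum_{i\le k}b_i(X^t_i(x)-X^t_i(y))$ is $|b|^2|x-y|$-sub-Gaussian. The same holds for $Z^t$.
\item The finite-dimensional distributions of $X^t$ are log-concave.
\item $\E\exp(-t^{1/3}g_k^{X^t}(x))=kt^{-1/3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For $X^t$ this is the $\mathbf H_t$-Brownian Gibbs property of $\fH^t$ \cite{CH16,Wu21a}. By the Cameron--Martin formula, adding $x^2/2$ to a bridge produces the factor $\exp(-\int z_k)$. The statement for $Z^t$ follows by Brownian scaling.

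(b) The variables $\mathcal Z_n(t,x)/p(t,x)^n$, $n\in\N$, are obtained from their values at $x=0$ by replacing $\dot W(s,y)$ with $\dot W(s,y+xs/t)$; see \cite[Section 1.2]{Nic}. These shears form a group of orthogonal maps of $L^2([0,t]\times\R)$ which tend weakly to zero as $|x|\to\infty$. Their action on the white noise is therefore measure preserving and mixing.

(c), (d) Wu \cite{Wu24} showed that the KPZ line ensemble is a limit in law of log-concave perturbations of independent Brownian motions or bridges. Part (d) is \cite[Corollary 1.5]{Wu24}. By \cite[Proposition 2.9]{Wu24}, for such a perturbation the mean of a convex function of finitely many centered values is at most its mean under the unperturbed law. Applied to exponentials, this gives the bound in (c) after centering, and that bound is preserved under limits in law and under Brownian scaling. No centering is needed, by (b).

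(e) This is the identity $\E\exp(\mathcal H^t_{k+1}(x)-\mathcal H^t_k(x))=k/t$ of \cite[Theorem 1.5]{DS}.
\end{proof}

By (d), every linear combination $\xi$ of finitely many values of $X^t$ or of $Z^t$ has a log-concave law. Borell's lemma \cite{Bor} then gives, for $b\in\R$ and $r>0$,
\begin{equation}\label{eq:Borell}
\bP(|\xi-b|\le r)\ge\tfrac34\quad\Longrightarrow\quad\bP(|\xi-b|>ur)\le Ce^{-cu}\ \text{ for all }u\ge0 .
\end{equation}

\subsection{One-point information}
The number of points $\mathcal A_i(0)$ above $-r$ has mean asymptotic to $\frac2{3\pi}r^{3/2}$, and its variance is at most its mean \cite{Sos}. By Chebyshev's inequality,
\begin{equation}\label{eq:Airy}
\bP\big(\mathcal A_1(0)-\mathcal A_n(0)<Cn^{2/3}\big)\ge0.99\qquad\text{for all }n\in\N.
\end{equation}
Write $a_k=\tA_k(0)$. In the form given by Borodin and Gorin \cite[Theorem 2.1]{BG}, the formula of \cite{ACQ,SS} reads
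\begin{equation}\label{eq:BG}
\E\exp\big(-u\,\mathcal Z_1(t,0)e^{t/24}\big)=\E\prod_{k\ge1}\big(1+ue^{t^{1/3}a_k}\big)^{-1},\qquad u\ge0 .
\end{equation}
We use it through the following identity in law; compare \cite{GS}.

\begin{lemma}\label{lem:onepoint}
Let $\xi_1,\xi_2,\dots$ be independent standard exponential variables, independent of $(a_k)$, and let $\Upsilon_t=\log\sum_k\xi_ke^{-t^{1/3}(a_1-a_k)}$. Then $X^t_1(0)$ has the law of $a_1+t^{-1/3}\Upsilon_t$. Moreover $\sup_{t\ge1}|\Upsilon_t|\in L^2$, and $\Upsilon_t\to\log\xi_1$ almost surely as $t\to\infty$.
\end{lemma}

\begin{proof}
The right side of \eqref{eq:BG} is the Laplace transform of $\sum_k\xi_ke^{t^{1/3}a_k}$, which proves the first claim. In particular $\sum_k\xi_ke^{a_k}$ has the finite mean $p(1,0)e^{1/24}$. For $t\ge1$ we have $\log\xi_1\le\Upsilon_t\le\log\sum_k\xi_ke^{a_k}-a_1$, and both bounds are in $L^2$. The limit follows from $a_1>a_2$ and dominated convergence.
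\end{proof}

\section{Proof of main results}\label{sec:proofs}
Given $t\ge1$ and an integer $n\ge2$, we use the parameters
\begin{equation}\label{eq:param}
\Lambda=\log(C_0nt),\qquad\eta=t^{-1/3}\Lambda^2,\qquad D=n^{2/3}+n\eta,\qquad\sigma=\Lambda^3D^{1/4}n^{-1/2}.
\end{equation}
Here $C_0$ is a large universal constant. Its only role is to make $\Lambda$ large, so that for instance $Ce^{C\Lambda-c\Lambda^2}\le e^{-10\Lambda}$. The constants absorbed in this way do not depend on $C_0$. We note that
\begin{equation}\label{eq:sigma}
n^{-1/3}\le\sigma\le\Lambda^4\big(n^{-1/3}+t^{-1/12}n^{-1/4}\big).
\end{equation}
Since $y\mapsto ye^{-\Lambda^2y}$ decreases on $[1,\infty)$, we also have
\begin{equation}\label{eq:tiny}
V_\tau(r)\le e^{-\Lambda^2},\qquad\beta_\tau(r)\le\omega:=t^{1/3}e^{-\Lambda^2}\qquad\text{for all }\tau\ge t,\ r\ge\eta .
\end{equation}
Once $n$ is fixed, we write $\hat X_k=\bar X_k-\bar X_n$ for $k\le n$.

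All three theorems rest on the next proposition, whose proof is given in Section~\ref{sec:key}.

\begin{proposition}\label{pro:key}
Let $t\ge1$, $n\ge2$ and $\tau,\tau'\ge t$. Put $\kappa=0$ if $\tau=\tau'$, and $\kappa=2\eta$ otherwise. There is a probability space carrying copies $X^{\rm in},X$ of $X^\tau$ and copies $Y^{\rm in},Y$ of $X^{\tau'}$, with $X^{\rm in}$ independent of $Y^{\rm in}$, on which the following holds with probability at least $1-e^{-10\Lambda}$. For all $k\le n$ and $|x|\le t$,
\begin{gather}
|\hat X_k(x)-\hat Y_k(x)|\le13\sigma+4n\kappa,\label{eq:key1}\\
|\bar X_k(x)-\bar X^{\rm in}_k(x)|\le\sigma\sqrt{n/k},\qquad|\bar Y_k(x)-\bar Y^{\rm in}_k(x)|\le\sigma\sqrt{n/k}.\label{eq:key2}
\end{gather}
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:rigid} and Theorem~\ref{thm:coupling}}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We prove the slightly stronger bound
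\begin{equation}\label{eq:rigid}
\sd\big(\bar X^\tau_k(0)\big)\le C\big(k^{-1/3}+t^{-1/12}k^{-1/4}\big)\log^4(2kt)\qquad\text{for all }\tau\ge t .
\end{equation}
Apply Proposition~\ref{pro:key} with $\tau'=\tau$ and $n=2k$. By \eqref{eq:key1} and \eqref{eq:key2}, the independent variables $\hat X_k^{\rm in}(0)$ and $\hat Y_k^{\rm in}(0)$ are within $18\sigma$ of each other with probability at least $3/4$. Hence there is $b\in\R$ with $\bP(|\hat X^{\rm in}_k(0)-b|\le18\sigma)\ge3/4$. By \eqref{eq:Borell} and \eqref{eq:sigma}, $\sd(\bar X^\tau_k(0)-\bar X^\tau_{2k}(0))$ is bounded by the right side of \eqref{eq:rigid}.

Use this bound for $k,2k,4k,\dots$ and sum. It follows that $\Xi_j=\bar X^\tau_{2^jk}(0)-\E\bar X^\tau_{2^jk}(0)$ converges in $L^2$ to a centered variable $\Xi$, and that $\|\Xi_0-\Xi\|_2$ is bounded by the right side of \eqref{eq:rigid} with a larger $C$. By Proposition~\ref{pro:inputs}(c), shifting the ensemble by $x$ changes $\Xi_j$ by at most $(|x|/2^jk)^{1/2}$ in $L^2$. Thus $\Xi$ is shift invariant, and ergodicity gives $\Xi=0$.
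\end{proof}

\begin{proposition}\label{pro:couple}
For $\tau\ge t\ge2$ there is a coupling of $X=X^t$ and $Y=X^\tau$ such that, with probability at least $1-t^{-10}$,
\begin{equation}\label{eq:couple}
|\bar X_k(x)-\bar Y_k(x)|\le C\big(t^{-1/12}+kt^{-1/3}\big)\log^6(kt)\qquad\text{for all }k\in\N,\ |x|\le t .
\end{equation}
\end{proposition}

\begin{proof}
Let $n_0=\lceil t^{1/4}\rceil+1$. For $n\ge n_0$ use the parameters \eqref{eq:param}, and put
\[
\delta_n=\Lambda^6(t^{-1/12}+nt^{-1/3}),\qquad b_n=\E\bar X_n(0)-\E\bar Y_n(0).
\]
Let $\mathsf C_n$ be the event that $\bar X_n$ and $\bar Y_n$ stay within $C\delta_n$ of their means on $[-t,t]$. By \eqref{eq:rigid} their standard deviations are at most $C\Lambda^4t^{-1/12}$. We apply \eqref{eq:Borell} with $u=\Lambda^2$ at integer points, and Lemma~\ref{lem:osc} with $u=\Lambda$ on unit intervals. This gives $\bP(\mathsf C_n^c)\le Cte^{-c\Lambda^2}\le e^{-10\Lambda}$ in any coupling.

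We next bound $b_n$. Take the coupling of Proposition~\ref{pro:key} at depth $n$. Outside an event of probability $2e^{-10\Lambda}$, \eqref{eq:key1} and $\mathsf C_n$ give
\begin{equation}\label{eq:shift}
|\bar X_k(x)-\bar Y_k(x)-b_n|\le C\delta_n\qquad\text{for all }k\le n,\ |x|\le t .
\end{equation}
By Lemma~\ref{lem:onepoint}, $X_1(0)-Y_1(0)$ has $L^2$ norm at most $C$, and its mean is at most $Ct^{-1/3}$ in absolute value. Take $k=1$ and $x=0$ in \eqref{eq:shift} and integrate over the event where it holds. The Cauchy--Schwarz inequality yields
\[
|b_n|\le C\big(\delta_n+t^{-1/3}+e^{-5\Lambda}\big)\le C\delta_n .
\]

Finally, use the coupling at depth $n_0$. For $k\le n_0$, \eqref{eq:couple} follows from \eqref{eq:shift}. For $k>n_0$ it follows from $\mathsf C_k$ and the bound on $b_k$. The probability of failure is at most $2\sum_{n\ge n_0}(C_0nt)^{-10}\le t^{-10}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
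Let $\tau\to\infty$ in Proposition~\ref{pro:couple}. By Theorem~\ref{thm:Wu} the couplings have a subsequential limit, which is a coupling of $\fH^t+x^2/2$ and $\tA+x^2/2$. The set of pairs satisfying \eqref{eq:couple} is closed, so it has probability at least $1-t^{-10}$ in the limit.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:TV} and Proposition~\ref{pro:lower}}
In this subsection $t\ge2$, and \eqref{eq:param} is used with $n=\lceil t^{1/4}\rceil+1$. In particular $\Lambda\le C\log t$. We first show that adjacent curves are rarely close.

\begin{lemma}\label{lem:gap}
For $\tau\ge t$, $i<n$ and $r\in[\eta,1]$, we have $\bP(\min_{[0,1]}g_i^{X^\tau}<r)\le Cir$.
\end{lemma}

\begin{proof}
Write $X=X^\tau$. Let $\phi$ equal $1$ on $[0,1]$, vanish outside $(-1,2)$, and be linear on $[-1,0]$ and $[1,2]$. Consider the Gibbs property on $[1,i]_\Z\times[-1,2]$, and add $2r\phi$ to each of the top $i$ curves. This increases $g_i^X$ and changes no other gap. So the weight \eqref{eq:weight} is multiplied by at least $e^{-4ir}$. If $g^X_i\ge-\eta$ on $[0,1]$ before the shift, then $g_i^X\ge r$ there afterwards. The Cameron--Martin formula gives
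\[
\bP\Big(\min_{[0,1]}g^X_i\ge r\Big)\ge\E\Big[e^{-\Theta};\ \min_{[0,1]}g^X_i\ge-\eta\Big],\qquad\Theta=2r\sum_{j\le i}\int\phi'\,dX_j+4ir^2+4ir .
\]
The integral is a difference of two unit increments, so $\E|\Theta|\le Cir$ by Proposition~\ref{pro:inputs}(c). By Lemma~\ref{lem:order}, $\bP(\min_{[0,1]}g_i^X<-\eta)\le e^{-10\Lambda}\le r$. Now use $e^{-\Theta}\ge1-|\Theta|$.
\end{proof}

We also need an elementary fact. Suppose that probability measures $P,P'$ have densities $W/N$ and $W'/N'$ with respect to one measure, where $N,N'$ are constants. If $|\log W-\log W'|\le\alpha$ on a set $\Omega$, then
\begin{equation}\label{eq:TVfact}
\TV(P,P')\le\alpha+P(\Omega^c)+P'(\Omega^c).
\end{equation}
Indeed, by symmetry we may assume $N\ge N'$. Then $W'/N'\ge(1-\alpha)W/N$ on $\Omega$, and hence $\int(W/N-W'/N')_+\le\alpha+P(\Omega^c)$.

\begin{proof}[Proof of Theorem~\ref{thm:TV}]
Total variation is lower semicontinuous under convergence in law. By Theorem~\ref{thm:Wu}, it suffices to prove the bound for $X=X^t$ and $Y=X^\tau$, uniformly in $\tau\ge t$.

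We may assume that $L\in\N$ and that $k^3Lt^{-1/12}(\log t)^7$ is below a small constant. Then $k+1\le t^{1/4}$ and $L+1\le t$. Let $I=[-L-1,L+1]$. In the coupling of Proposition~\ref{pro:couple}, with probability at least $1-t^{-10}$,
\[
|X_i-Y_i|\le\rho:=C_1kt^{-1/12}(\log t)^6\qquad\text{on }I,\text{ for all }i\le k+1 .
\]
Here we used $X_i=i\bar X_i-(i-1)\bar X_{i-1}$. We take $C_1$ large enough that $\rho\ge\eta$. By our assumption we may also suppose that $5\rho\le1$.

The boundary data of $X$ consist of $X_{k+1}|_I$ and the values of $X_1,\dots,X_k$ at the ends of $I$. Let $P$ be the resampling law of Definition~\ref{def:Gibbs} determined by these data, and let $Q$ be the corresponding law for $Y$. Let $\mathsf G$ be the event that the two sets of boundary data differ by at most $\rho$. Thus $\bP(\mathsf G^c)\le t^{-10}$.

Let $w_i$ vanish on $[-L,L]$, equal $Y_i-X_i$ at the ends of $I$, and be linear on the two remaining unit intervals. Let $P'$ be the law of $\tilde z-w$ when $\tilde z\sim Q$. The laws $P'$ and $Q$ have the same restriction to $[-L,L]$. By convexity of total variation, the distance to be bounded is at most
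\begin{equation}\label{eq:TVavg}
t^{-10}+\E\big[\TV(P,P');\mathsf G\big].
\end{equation}

We now compare $P$ and $P'$ with independent bridges having the endpoints of $X$. The density of $P$ is proportional to the weight $W$ in \eqref{eq:weight}. By the Cameron--Martin formula, the density of $P'$ is proportional to
\[
W'(z)=\exp\Big(-\sum_{i\le k}\int_I\big(z_i+V_\tau(\tilde z_i-\tilde z_{i+1})\big)-\sum_{i\le k}\int_Iw_i'\,dz_i\Big),
\]
where $\tilde z_i=z_i+w_i$ for $i\le k$ and $\tilde z_{k+1}=Y_{k+1}$. With $z_{k+1}=X_{k+1}$, let $\Omega$ be the set of $z$ such that
\[
\min_I(z_i-z_{i+1})\ge3\rho\quad\text{and}\quad|z_i(\pm(L+1))-z_i(\pm L)|\le2\Lambda\qquad\text{for all }i\le k.
\]
Suppose that $\mathsf G$ occurs. If $z\in\Omega$, then all gaps of $z$ and of $\tilde z$ are at least $\rho\ge\eta$. By \eqref{eq:tiny},
\[
|\log W-\log W'|\le4k(L+1)e^{-\Lambda^2}+4k\rho\Lambda\qquad\text{on }\Omega .
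\]
Conversely, $z\in\Omega$ whenever $\tilde z$ has all gaps at least $5\rho$ and all the above increments at most $\Lambda$. Averaging over the boundary data, Lemma~\ref{lem:gap}, stationarity and Proposition~\ref{pro:inputs}(c) give
\[
\E\big[P(\Omega^c)+P'(\Omega^c);\mathsf G\big]\le Ck^2L\rho+Cke^{-\Lambda^2/2}.
\]
By \eqref{eq:TVfact}, the quantity \eqref{eq:TVavg} is at most $Ck^2L\rho\Lambda\le Ck^3Lt^{-1/12}(\log t)^7$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:lower}]
Let $f$ have a bounded continuous derivative. By Lemma~\ref{lem:onepoint} and dominated convergence,
\[
t^{1/3}\big(\E f(\fH^t_1(0))-\E f(a_1)\big)\longrightarrow\E[\log\xi_1]\,\E f'(a_1)=-\gamma\,\E f'(a_1).
\]
Take $f(r)=\arctan r$ for the first claim and $f(r)=r$ for the second.
\end{proof}

\section{Proof of Proposition~\ref{pro:key}}\label{sec:key}
Throughout this section $t\ge1$ and $n\ge2$ are fixed, and we use \eqref{eq:param}.

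\subsection{The dynamics}\label{sec:dyn}
We move only finitely many coordinates, in a way that preserves the law of the ensemble exactly. Let $R\in\N$ and $h^{-1}\in\N$. We call the elements of $h\Z$ grid points. For a grid point $y$ let $\chi_y(x)=(1-|x-y|/h)_+$.

Let $X$ be one of the ensembles $X^\tau$ or $Z^\tau$, with gravity $a$ and potential $V$. Freeze $X$ outside $[1,n]_\Z\times(-R,R)$. Freeze also the difference between each curve and its linear interpolation through the grid points. What remains is the vector
\[
\mathbf x=\big(X_k(y):k\le n,\ y\in h\Z\cap(-R,R)\big).
\]
Increasing the coordinate $X_k(y)$ by $b$ adds $b\chi_y$ to the curve $X_k$. For Brownian bridges the frozen differences are independent of the grid values. Hence, given the frozen data, $\mathbf x$ has density proportional to $e^{-U}$, where
\[
U=\sum_{k\le n}\ \sum_{y\in h\Z\cap[-R,R)}\frac{(X_k(y+h)-X_k(y))^2}{2h}+\sum_{k\le n}\int_{-R}^R\big(aX_k+V(g^X_k)\big).
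\]
The function $U$ is smooth and uniformly convex. Let $B$ be a standard Brownian motion of the same dimension as $\mathbf x$, independent of $X$. The equation
\[
d\mathbf x=-h^{-1}\nabla U(\mathbf x)\,ds+\sqrt{2/h}\,dB
\]
has a unique global strong solution, and it is reversible with respect to $e^{-U}$. We obtain a continuous process $X_k(x,s)$, $s\ge0$, such that $X(\cdot,s)$ has the law of $X$ for each $s$.

Let $\Delta_hf(y)=h^{-2}(f(y+h)-2f(y)+f(y-h))$. Put $p^X_0=0$ and
\[
p^X_k(y,s)=-\frac1h\int\chi_y(x)\,V'(g^X_k(x,s))\,dx\ \ge0 .
\]
The drift of $X_k(y)$ is $\Delta_hX_k-a+p^X_k-p^X_{k-1}$. Summing over the top $k\le n$ curves gives, at grid points in $(-R,R)$,
\begin{equation}\label{eq:SDE}
d\bar X_k=\big(\Delta_h\bar X_k-a+k^{-1}p_k^X\big)ds+\frac1k\sqrt{2/h}\,\sum_{i\le k}dB_{i,y}.
\end{equation}

\subsection{The maximum principle}
Let $\tau,\tau',\tau''\ge t$. Start three processes $X,Y,Z$ from independent copies of $X^\tau$, $X^{\tau'}$ and $Z^{\tau''}$, and drive them by the same $B$. Let $\kappa$ be as in Proposition~\ref{pro:key}, and put $\zeta=n^{-2}$. Given $T\ge1$, let $\mathsf{Reg}$ be the event that the following hold on $[-R,R]\times[0,T]$.
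\begin{enumerate}[label=(R\arabic*)]
\item $g_k^Y\ge-\eta$ and $g_k^Z\ge-\eta$ for all $k<n$.
\item At each time, each of the top $n$ curves of $X$, $Y$ and $Z$ varies by at most $\zeta/4$ over any interval of length $h$.
\end{enumerate}
The probability of (R1) is controlled by Lemma~\ref{lem:order}, uniformly in $h$. By Lemma~\ref{lem:osc}, applied to $CRTh^{-3}$ boxes of width $2h$, the probability of (R2) tends to $1$ as $h\to0$. We always choose $h$ last.

\begin{lemma}\label{lem:max}
Let $\theta\in(8\omega,1]$, $\ell\in\N$, and let $x_0$ be a grid point. Suppose that
\[
Q=[x_0-\ell,x_0+\ell]\times[s_0-\ell^2,s_0]\subset[-R,R]\times[0,T].
\]
Put $F_k=\hat X_k-(1-\theta)\hat Y_k-\theta\hat Z_k$. Assume that $\mathsf{Reg}$ occurs, that each of $\bar X_n,\bar Y_n,\bar Z_n$ has oscillation at most $\sigma_0$ on $Q$, and that $F_k(x,s)\le\theta\ell^2/8$ for all $k\le n$ and all $(x,s)\in Q$ with $x\in h\Z$. Then
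\[
F_k(x_0,s_0)\le2\sigma_0+\frac n2(\kappa+2\theta\eta+\zeta)\qquad\text{for all }k\le n .
\]
\end{lemma}

\begin{proof}
Put $q=\kappa+2\theta\eta+\zeta$. For $k\in[1,n]_\Z$ and $(x,s)\in Q$ with $x\in h\Z$, define
\[
u_k(x,s)=\bar X_k-(1-\theta)\bar Y_k-\theta\bar Z_k-\frac\theta8\big((x-x_0)^2+s_0-s\big)-\frac q2(n-k).
\]
The noise terms in \eqref{eq:SDE} cancel, so $u_k$ is continuously differentiable in $s$. The three gravities contribute $-\theta/2$, and the quadratic term contributes $3\theta/8$. Therefore, for $|x-x_0|<\ell$,
\begin{equation}\label{eq:PDE}
(\partial_s-\Delta_h)u_k=-\frac\theta8+\frac1k\big(p^X_k-(1-\theta)p_k^Y-\theta p_k^Z\big).
\end{equation}

Suppose that $u$ attains its maximum $m$ at a point $(k,y,s)$ with $k<n$, $|y-x_0|<\ell$ and $s>s_0-\ell^2$. There $\partial_su_k\ge0$ and $\Delta_hu_k\le0$, so \eqref{eq:PDE} is nonnegative.

Let $G_j=j(u_j(y,s)-m)$ for $j\in[1,n]_\Z$, and $G_0=0$. Then $G_j\le0$ for all $j$ and $G_k=0$. Hence $2G_k-G_{k-1}-G_{k+1}\ge0$. Terms linear in $j$ drop out of this expression, and it reads
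\[
g^X_k-(1-\theta)g_k^Y-\theta g_k^Z\ge q\qquad\text{at }(y,s).
\]
By (R2), on the whole support of $\chi_y$ we have, at time $s$,
\[
g^X_k\ge(1-\theta)(g_k^Y+\kappa)+\theta(g^Z_k+2\eta).
\]
The function $\beta_\tau$ is decreasing and convex, so on this support
\[
\beta_\tau(g_k^X)\le(1-\theta)\beta_\tau(g^Y_k+\kappa)+\theta\beta_\tau(g^Z_k+2\eta).
\]
By (R1) and \eqref{eq:tiny}, $\beta_\tau(g_k^Z+2\eta)\le\omega$. We also have $\beta_\tau(g^Y_k+\kappa)\le\beta_{\tau'}(g^Y_k)+\omega$. This is trivial if $\tau=\tau'$, and otherwise it follows again from (R1) and \eqref{eq:tiny}. Integrating against the probability density $\chi_y/h$ gives $p^X_k\le(1-\theta)p^Y_k+\omega$ at $(y,s)$. As $p_k^Z\ge0$, the right side of \eqref{eq:PDE} is at most $-\theta/8+\omega<0$. This is a contradiction.

The maximum is therefore attained where $k=n$, or $|x-x_0|=\ell$, or $s=s_0-\ell^2$. Let $f=\bar X_n-(1-\theta)\bar Y_n-\theta\bar Z_n$. At all such points $u_k\le f$, because $F_n=0$ and $F_k\le\theta\ell^2/8$. Consequently
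\[
F_k(x_0,s_0)+f(x_0,s_0)-\frac{qn}2\le u_k(x_0,s_0)\le\max_Qf .
\]
Since $\osc_Qf\le2\sigma_0$, the lemma follows.
\end{proof}

We apply Lemma~\ref{lem:max} in two steps. The first, with $\theta=1$, gives a rough bound on each ensemble. The second uses small $\theta$ to halve the difference of two ensembles repeatedly.

\subsection{A rough bound}

\begin{lemma}\label{lem:rough}
For $\tau\ge t$, $k\le n$ and $u\ge0$, we have $\bP(|\hat X^\tau_k(0)|>uD)\le Ce^{-cu}$. The same holds for $Z^\tau$.
\end{lemma}

\begin{proof}
Since $Z^\tau(0)=2^{1/3}X^\tau(0)$, it is enough to treat $X^\tau$. Let $m=\max_{k\le n}\E|\hat X^\tau_k(0)|$, which is finite by log-concavity. By \eqref{eq:Borell} it suffices to show that $m\le CD$.

Let $\ell=\lceil K\sqrt{nm+D}\rceil$, where $K$ is a universal constant chosen below. Take $R=\ell$, $T=\ell^2$ and $Q=[-\ell,\ell]\times[0,T]$. Choose $\tau'=\tau''$ large, and then $h$ small. Each of the following then has probability at least $0.98$, with $C$ independent of $K$.
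\begin{enumerate}[label=(\roman*)]
\item $\mathsf{Reg}$ occurs. This follows from \eqref{eq:order1} with $w=\eta(\tau')^{1/3}$, as $\tau'\to\infty$.
\item $\max_k|\hat X_k(0,T)|\le50nm$, by Markov's inequality.
\item $\max_k|\hat Z_k(0,T)|\le Cn^{2/3}$. This follows from Theorem~\ref{thm:Wu} and \eqref{eq:Airy}, because $0\le\hat{\mathcal A}_k\le\mathcal A_1-\mathcal A_n$.
\item On $Q$, the oscillations of $\bar X_k,\bar Y_k,\bar Z_k$ are at most $C\sqrt\ell$ for all $k\le n$, and at most $C\sqrt{\ell/n}$ for $k=n$. This is Lemma~\ref{lem:osc} with $u=C\sqrt k$ and with $u=C$.
\item $g_k^X(0,T)\ge-\eta$ for all $k<n$. By Proposition~\ref{pro:inputs}(e), this fails with probability at most $n^2e^{-\Lambda^2}$.
\end{enumerate}
Suppose that all five hold. On $Q$ we have
\[
\hat X_k-\hat Z_k\le50nm+Cn^{2/3}+C\sqrt\ell\le\ell^2/8,
\]
provided that $K$ is large. Fix such a $K$. Lemma~\ref{lem:max} with $\theta=1$ gives
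\[
\hat X_k(0,T)\le Cn^{2/3}+C\sqrt{\ell/n}+2n\eta+1\le C(D+m^{1/4}).
\]
In the other direction, (v) gives
\[
\hat X_k(0,T)=\frac1{kn}\sum_{i\le k<j\le n}\big(X_i(0,T)-X_j(0,T)\big)\ge-n\eta\geq -D .
\]
Thus $|\hat X^\tau_k(0)|\le C(D+m^{1/4})$ with probability at least $0.9$. By \eqref{eq:Borell}, $m\le C(D+m^{1/4})$. As $D\ge1$, this implies $m\le CD$.
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Proposition~\ref{pro:key}]
Take $\tau''=t$ and
\[
D_1=\Lambda^3D,\quad\ell=\lceil12\sqrt{D_1}\rceil,\quad J=\lceil4\Lambda\rceil,\quad T=J\ell^2,\quad r=2(J+1)\ell,\quad R=\lceil t\rceil+r .
\]
The ensembles $X^{\rm in},Y^{\rm in}$ in the proposition will be the configurations at time $0$, and $X,Y$ will be those at time $T$. Since $1\le D\le2n\Lambda^2$ and $\Lambda$ is large,
\begin{equation}\label{eq:sizes}
\Lambda\sqrt r\le C\Lambda^{9/4}D^{1/4}\le\sigma\sqrt n,\qquad D_1/\sigma=D^{3/4}n^{1/2}\le e^{2\Lambda},\qquad R,T\le e^{C\Lambda}.
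\end{equation}
For an integer $x_*\in[-t,t]$ and $j\in[0,J]_\Z$, let
\[
Q_j=\{x:|x-x_*|\le(J+1-j)\ell\}\times[j\ell^2,T].
\]
Consider the event that $\mathsf{Reg}$ occurs, that it also occurs with $X$ and $Y$ exchanged, and that for all such $x_*$ and all $k\le n$,
\[
\osc_{Q_0}\bar X_k\le\Lambda\sqrt{r/k},\qquad|\hat X_k(x_*,0)|\le\Lambda^2D,
\]
together with the same bounds for $Y$ and $Z$. By Lemmas~\ref{lem:rough}, \ref{lem:osc} and~\ref{lem:order}, for small $h$ this event fails with probability at most $Ce^{C\Lambda-c\Lambda^2}\le e^{-10\Lambda}$. We work on it from now on, and fix $x_*$.

The bounds \eqref{eq:key2} follow from \eqref{eq:sizes}. Also, $\bar X_n,\bar Y_n,\bar Z_n$ oscillate by at most $\sigma$ on $Q_0$, and
\begin{equation}\label{eq:crude}
|\hat X_k|,\ |\hat Y_k|,\ |\hat Z_k|\le\Lambda^2D+2\Lambda\sqrt r\le D_1\qquad\text{on }Q_0 .
\end{equation}
Put $M_*=12\sigma+4n\kappa$ and $M_j=\max\{2^{1-j}D_1,M_*\}$. We claim that for each $j\in[0,J]_\Z$,
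\begin{equation}\label{eq:induct}
\hat X_k(x,s)-\hat Y_k(x,s)\le M_j\qquad\text{for all }k\le n\text{ and all }(x,s)\in Q_j\text{ with }x\in h\Z .
\end{equation}
By \eqref{eq:crude} this holds for $j=0$, and it holds for all $j$ if $M_*\ge2D_1$. So assume that $M_*<2D_1$ and that \eqref{eq:induct} holds for some $j<J$.

Set $\theta=M_j/(16D_1)$. By \eqref{eq:sizes} we have $1/8\ge\theta\ge\frac12e^{-2\Lambda}>8\omega$. Let $(x_0,s_0)\in Q_{j+1}$ with $x_0\in h\Z$. The box $Q$ of Lemma~\ref{lem:max} is contained in $Q_j$. At its grid points,
\[
F_k=\hat X_k-\hat Y_k+\theta(\hat Y_k-\hat Z_k)\le M_j+2\theta D_1=18\theta D_1\le\theta\ell^2/8 .
\]
The lemma therefore applies with $\sigma_0=\sigma$. Using $n\eta\le D_1$ and $n\zeta\le\sigma$, we obtain at $(x_0,s_0)$
\[
\hat X_k-\hat Y_k\le F_k+2\theta D_1\le3\sigma+n\kappa+3\theta D_1\le\frac{M_*}4+\frac{M_j}4\le\frac{M_j}2\le M_{j+1}.
\]
This proves \eqref{eq:induct}.

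By \eqref{eq:sizes} and the choice of $J$, we have $2^{1-J}D_1\le\sigma$, so $M_J=M_*$. By (R2), passing from grid points to arbitrary $x$ costs at most $\zeta\le\sigma$. Hence $\hat X_k-\hat Y_k\le13\sigma+4n\kappa$ at time $T$ for $|x-x_*|\le\ell$. These intervals cover $[-t,t]$. Exchanging $X$ and $Y$ gives the opposite inequality, and \eqref{eq:key1} follows.
\end{proof}

\appendix
\section{Tail bounds}\label{sec:tail}
In this appendix $X_k(x,s)$ is the process of Section~\ref{sec:dyn}, started from $X^\tau$ or from $Z^\tau$ with $\tau\ge1$. The constants do not depend on $\tau,n,R$ or $h$. Taking $s=0$ gives bounds for the ensembles themselves. A \emph{box of width $r$} is a set $[x,x+r]\times[s,s+r^2]$ with $x\in\R$ and $s\ge0$.

\begin{lemma}\label{lem:osc}
For every $k\le n$, every box $Q$ of width $r$ and every $u\ge0$,
\[
\bP\big(\osc_Q\bar X_k>u\sqrt{r/k}\big)\le Ce^{-cu^2}.
\]
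\end{lemma}

\begin{proof}
By Proposition~\ref{pro:inputs}(c), $\bar X_k(x,s)-\bar X_k(x',s)$ is $|x-x'|/k$-sub-Gaussian. To treat time increments, fix $x$ and $s<s'$. Put $b=\sqrt{s'-s}$ and
\[
\Phi(v)=\frac1b\int_x^{x+b}\bar X_k(y,v)\,dy .
\]
By Jensen's inequality, $\Phi(v)-\bar X_k(x,v)$ is $b/k$-sub-Gaussian for each $v$.

Given the frozen data, $\Phi$ is an affine function of $\mathbf x$. Since $\int\chi_y=h$ and $\sum_y\chi_y\le1$, the squared norm of its gradient is
\[
\frac1{kb^2}\sum_y\Big(\int_x^{x+b}\chi_y\Big)^2\le\frac h{kb}.
\]
Let $A$ be the integral over $[s,s']$ of the drift of $\Phi$. Then $N=\Phi(s')-\Phi(s)-A$ is a centered Gaussian variable with variance at most $2(s'-s)/(kb)=2b/k$. Time reversal of $[s,s']$ leaves $A$ unchanged. By reversibility, $N'=\Phi(s)-\Phi(s')-A$ has the same law as $N$. By the Cauchy--Schwarz inequality, $\Phi(s')-\Phi(s)=(N-N')/2$ is $2b/k$-sub-Gaussian.

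Combining these bounds by H\"older's inequality shows that $\bar X_k(x,s)-\bar X_k(x',s')$ is sub-Gaussian with parameter $C(|x-x'|+|s-s'|^{1/2})/k$. In the associated metric, $Q$ is covered by $C\epsilon^{-6}$ balls of radius $\epsilon\sqrt{r/k}$ for each $\epsilon\in(0,1]$. Its diameter and its entropy integral are thus at most $C\sqrt{r/k}$. The lemma follows from the tail form of Dudley's inequality \cite[Section 8.1]{Ver}.
\end{proof}

\begin{lemma}\label{lem:order}
For $T\ge1$ and $w\ge1$,
\begin{equation}\label{eq:order1}
\bP\Big(\min_{k<n}\ \min_{[-R,R]\times[0,T]}g^X_k<-w\tau^{-1/3}\Big)\le Cn^5\tau^2RT\,e^{-cw}.
\end{equation}
In particular, if $\tau\ge t$, this minimum is below $-\eta$ with probability at most $Cn^5t^2RTe^{-c\Lambda^2}$.
\end{lemma}

\begin{proof}
Cover the region by $CRTn^3\tau^2$ boxes of width $r=\tau^{-2/3}/n$. Fix one box and one $k<n$. By Proposition~\ref{pro:inputs}(e) and Markov's inequality, $g^X_k$ is below $-w\tau^{-1/3}/2$ at a given corner with probability at most $ne^{-cw}$. Recall that $g_k^X=2S_k-S_{k-1}-S_{k+1}$ with $S_j=j\bar X_j$. By Lemma~\ref{lem:osc} with $u=w/8$, the oscillation of $g_k^X$ on the box exceeds $4u\sqrt{nr}=w\tau^{-1/3}/2$ with probability at most $Ce^{-cw^2}$. A union bound proves \eqref{eq:order1}.

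For the last claim, take $w=\Lambda^2y$ with $y=(\tau/t)^{1/3}\ge1$, and use $y^6e^{-c\Lambda^2y}\le Ce^{-c\Lambda^2}$.
\end{proof}

\end{document}
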